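\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{Non-cyclic torsion of genus two Jacobians\\ in unirational families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the non-cyclic finite abelian groups $G$ for which the moduli
space of genus two curves with an embedding of $G$ into the Jacobian has
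a component unirational over $\QQ$. There are sixteen such groups.
For every other non-cyclic group, each component defined over $\QQ$ has
non-negative Kodaira dimension. The pluricanonical forms come from
Jacobi liftings, from products of theta functions and from covers of $\PP^3$
branched along planes.
\end{abstract}

\section{Introduction}

The fifteen groups in Mazur's theorem on the torsion of elliptic curves
(see \cite{M}) have a geometric description. They are exactly the groups whose
modular curve has a component rational over $\QQ$. For Jacobians of genus two
no analogue of Mazur's theorem is known, but one can ask for the analogue
of this geometric list. We put
$[n_1,\dots,n_r]=\ZZ/n_1\times\dots\times\ZZ/n_r$, and we denote by $A_2(G)$
the coarse moduli space of genus two curves with an embedding of
a finite abelian group $G$ into the Jacobian. Balakrishnan, Najman, Shnidman
and Sutherland ask, among other things, for which $G$ this space has
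a unirational component (see \cite[Question (11)]{BNSS}).

Borisov proved that only finitely many subgroups of finite index in
$\Sp_4(\ZZ)$ give a threefold which is not of general type (see \cite{Bo}).
Thus the list is finite. Gritsenko constructed canonical forms on the moduli
space of $(1,t)$-polarised abelian surfaces for all but twenty values of $t$
(see \cite{G1}). This restricts the exponent of $G$ to these values, for most
of which the latter moduli space is unirational (see \cite{GP}).
On the constructive side, Bruin, Flynn and Testa parametrised the group $[3,3]$
(see \cite{BFT}), and Elkies parametrised points of order $5$, also with
some structure of level $2$ (see \cite{E}). Many further examples and families
can be found in \cite{HLP} and \cite{BNSS}.

In this paper we answer the question on unirationality over $\QQ$ for all
non-cyclic groups. In Theorem \ref{thm-main} we prove that the answer consists of
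the non-cyclic subgroups of
\begin{equation}\label{eq-max}
[2,10],\ \ [2,12],\ \ [3,6],\ \ [2,2,6],\ \ [2,2,8],\ \ [2,4,4],\ \ [2,2,2,4].
\end{equation}
For the other non-cyclic groups no component defined over $\QQ$ is even uniruled.

In \S\ref{sec-main} we reduce the theorem to a finite list of cases.
Most groups of rank two are excluded in \S\ref{sec-lift} by the Jacobi lifting
with level of Cl\'ery and Gritsenko. In \S\ref{sec-theta} we construct three
more cusp forms of weight $3$ from theta functions. The remaining groups
are excluded in \S\ref{sec-planes}, where in two cases we use a
pluricanonical form instead of a cusp form. In \S\ref{sec-fam} we give
the families for the groups (\ref{eq-max}).

\section{Modular threefolds and torsion subgroups}\label{sec-main}

Let $e_1,e_2,f_1,f_2$ be the standard basis of the space $\QQ^4$ of row vectors,
with the symplectic form $\la e_i,f_i\ra=1$. For a finite subgroup
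$T<(\QQ/\ZZ)^4$ we put
$$
\Gamma(T)=\{\gamma\in\Sp_4(\ZZ)\mid t\gamma=t\ \ \forall\,t\in T\},\qquad
X(T)=\Gamma(T)\backslash\HH_2 .
$$
Every component of $A_2(G)$ over $\CC$ is birational to some $X(T)$ with
$T\cong G$. We write $\kappa(T)$ for the Kodaira dimension of a smooth projective
model of $X(T)$. If $T'<T$, then $X(T)$ is a finite cover of $X(T')$ and
$\kappa(T)\ge\kappa(T')$. By Freitag's criterion (see \cite[Kap.~III]{F})
a non-zero cusp form of weight $3$ for $\Gamma(T)$ defines a canonical form
on any such model, so it gives $\kappa(T)\ge0$.

\begin{definition}
We call $T$ {\bf real} if for every $n$ the Weil pairing of level $n$
takes only the values $\pm1$ on $T[n]$. A group $T\cong[M,N]$, where $M$ is
a squarefree divisor of $N$, is called {\bf isotropic} if the Weil
pairing of level $M$ is trivial on $T[M]$.
\end{definition}

The Weil pairings are regular functions on $A_2(G)$, defined over $\QQ$,
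whose values are roots of unity. Hence a geometrically irreducible component
defined over $\QQ$ corresponds to a real $T$. If $T$ is real and $p$ is odd,
then the pairing is trivial on $T[p]$, and $T[p]$ has rank at most $2$.

The map $\Sp_4(\ZZ)\to\Sp_4(\ZZ/n)$ is onto. We may therefore put $T$ into
a normal form separately at each prime. In particular we may assume that
\begin{equation}\label{eq-normal}
T=\la e_1/M,\ e_2/N\ra\qquad\text{or}\qquad T=\la f_2/2,\ e_2/N\ra
\end{equation}
if $T$ is isotropic of type $[M,N]$ or non-isotropic of type $[2,N]$ respectively.

\begin{theorem}\label{thm-main}
For a non-cyclic finite abelian group $G$ the following conditions
are equivalent.

{\rm (a)} $A_2(G)$ has a component which is unirational over $\QQ$.

{\rm (b)} $A_2(G)$ has a geometrically irreducible component, defined over $\QQ$,
of Kodaira dimension $-\infty$.

{\rm (c)} $G$ is one of the sixteen groups
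\begin{gather*}
[2,2],\ [2,4],\ [2,6],\ [2,8],\ [2,10],\ [2,12],\ [3,3],\ [3,6],\ [4,4],\\
[2,2,2],\ [2,2,4],\ [2,2,6],\ [2,2,8],\ [2,4,4],\ [2,2,2,2],\ [2,2,2,4].
\end{gather*}
\end{theorem}

\begin{proof}
The proof depends on the constructions of the next four sections.
Clearly (a) implies (b). The groups in (c) are the non-cyclic subgroups of the
groups (\ref{eq-max}), so (c) implies (a) by Theorem \ref{thm-fam}.

Assume (b), and let $T\cong G$ be real with $\kappa(T)=-\infty$. Then $T$ contains
none of the groups of Theorems \ref{thm-lift}, \ref{thm-four}, \ref{thm-18}
and \ref{thm-planes}. In particular its exponent $N$ belongs to
$$
\cE=\{1,\dots,12,\ 14,\ 15,\ 16,\ 18,\ 20,\ 24,\ 30,\ 36\}.
$$

1) Suppose that $T[p]$ is not cyclic for some odd prime $p$. Then $p\le11$.
The isotropic groups $[5,5]$, $[7,7]$ and $[11,11]$ are excluded, so $p=3$.
The isotropic groups $[3,9]$, $[3,12]$ and $[3,15]$ are excluded, so $N=3$ or $6$.
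Since $[6,6]$ is excluded, $G$ is $[3,3]$ or $[3,6]$.

2) Suppose that the odd part of $T$ is cyclic. Then $T$ contains a subgroup of
type $[2,N]$. Let $N>12$. If this subgroup is isotropic, then it contains an
isotropic $[2,10]$, $[2,14]$, $[2,16]$, $[2,18]$ or $[2,24]$.
If it is not isotropic, then $2N\notin\cE$ or $N=18$.
All these cases are excluded, so $N\le12$.

If $N=12$, then $G=[2,12]$, because $[4,12]$ and $[2,2,12]$ are excluded.
If $N=10$, then $G=[2,10]$, because any three-dimensional subspace of $\FF_2^4$
contains an isotropic plane. If $N=8$, then the exclusion of $[4,8]$ and
$[2,2,2,8]$ leaves $[2,8]$ and $[2,2,8]$. If $N=6$, then the exclusion of
$[2,2,2,6]$ leaves $[2,6]$ and $[2,2,6]$. Finally let $N\le4$.
Since $T$ is real, the pairing of level $2$ is trivial on $2T$, and
$2T$ has rank at most $2$. The only such group missing from (c)
is $[2,2,4,4]$, and it is excluded.
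\end{proof}

\section{Jacobi lifting and the groups of rank two}\label{sec-lift}

Let $u_1,u_2,v_1,v_2$ be a basis of $\QQ^4$ in which $u_1,v_1$ are orthogonal
to $u_2,v_2$ and $\la u_2,v_2\ra=t\la u_1,v_1\ra>0$. The stabiliser in
$\Sp_4(\QQ)$ of the two lattices
\begin{equation}\label{eq-lattices}
\la u_1,u_2,v_1,v_2\ra\ \supset\ \la u_1,u_2,Mv_1,Mv_2\ra
\end{equation}
is conjugate, by a rational similitude, to the Hecke type subgroup $\Gamma_t(M)$
of the paramodular group $\Gamma_t=\Gamma_t(1)$. We use two known results.

\begin{proposition}\label{prop-known}
{\rm 1) (\cite{G1})} If $t\notin\cE$, then there is a non-zero cusp form of
weight $3$ for $\Gamma_t$.

{\rm 2) (\cite[Theorem 2.2]{CG})} A non-zero Jacobi cusp form of weight $3$
and index $t$ for $\Gamma_0(M)$, with trivial character, lifts to a non-zero
cusp form of weight $3$ for $\Gamma_t(M)$, with trivial character.
\end{proposition}

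The Jacobi forms which we need can be found by counting.

\begin{lemma}\label{lem-count}
Let $M$ be squarefree. The space of Jacobi cusp forms of weight $3$ and index $t$
for $\Gamma_0(M)$ has dimension at least $d-c$, where
$$
d=\sum_{i=2}^{t}\dim M_{2i}(\Gamma_0(M)),\qquad
c=\sum_{h\mid M}\ \sum_{r=1}^{t-1}
\Bigl(\Bigl\lfloor\frac{hr^2}{4t}\Bigr\rfloor+1\Bigr).
$$
\end{lemma}

\begin{proof}
Let $\phi_{-2,1}$, $\phi_{0,1}$ and $\phi_{-1,2}$ be the standard weak Jacobi forms
(see \cite[\S9]{EZ}). The functions
$$
\phi_{-1,2}\sum_{i=2}^{t}g_i\,\phi_{-2,1}^{\,i-2}\,\phi_{0,1}^{\,t-i},
\qquad g_i\in M_{2i}(\Gamma_0(M)),
$$
form a $d$-dimensional space of weak Jacobi forms of weight $3$ and index $t$.
The group $\Gamma_0(M)$ has one cusp of width $h$ for each $h\mid M$.
At this cusp the Fourier coefficients $a(n,r)$ have $n\in h^{-1}\ZZ_{\ge0}$.
They are odd in $r$, and they depend only on $4tn-r^2$ and on $r$ modulo $2t$.
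So we obtain a cusp form as soon as $a(n,r)=0$ for $1\le r\le t-1$ and
$0\le 4tn\le r^2$ at every cusp. These are $c$ linear conditions.
\end{proof}

For even $k\ge4$ and $M=2,3,5,6,7,11$ the dimension of $M_k(\Gamma_0(M))$ is
$$
\lfloor k/4\rfloor+1,\quad \lfloor k/3\rfloor+1,\quad 2\lfloor k/4\rfloor+1,\quad
k+1,\quad 2\lfloor k/3\rfloor+1,\quad k
$$
respectively. This gives the following table, in which always $d>c$.
$$
\begin{array}{c|c|c|c||c|c|c|c}
[M,N]&t&d&c&[M,N]&t&d&c\\ \hline
{[2,10]}&5&10&9&{[3,12]}&4&8&7\\
{[2,14]}&7&18&17&{[3,15]}&5&12&11\\
{[2,16]}&16&79&78&{[5,5]}&5&16&15\\
{[2,18]}&9&28&27&{[6,6]}&6&45&43\\
{[2,24]}&24&167&166&{[7,7]}&7&38&35\\
{[3,9]}&9&35&34&{[11,11]}&11&130&120
\end{array}
$$

\begin{theorem}\label{thm-lift}
We have $\kappa(T)\ge0$ in each of the following cases:

{\rm 1)} $T$ is cyclic of order $N\notin\cE$;

{\rm 2)} $T$ is isotropic of one of the twelve types in the table;

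{\rm 3)} $T$ is real and non-isotropic, of type $[2,N]$ with $2N\notin\cE$
or of type $[6,6]$.
\end{theorem}

\begin{proof}
It is enough to find lattices (\ref{eq-lattices}) preserved by $\Gamma(T)$
for a pair $(M,t)$ covered by Proposition \ref{prop-known} and the table.
For any $T'<T$ the group $\Gamma(T)$ preserves the preimage of $T'$ in $\QQ^4$
and the dual of this lattice.

1) For $T=\la e_2/N\ra$ we take $\la e_1,e_2,f_1,Nf_2\ra$, with $M=1$ and $t=N$.

2) Let $T$ be as in (\ref{eq-normal}). In the table $t=N/M$ or $t=N$.
In the first case we take
$\la e_1,e_2,f_1,tf_2\ra\supset\la e_1,e_2,Mf_1,Nf_2\ra$.
In the second case we take $\Lambda=\la e_1,e_2,f_1,Nf_2\ra$ and
$$
\Lambda\cap(M\ZZ^4+\ZZ e_1)=\la e_1,Me_2,Mf_1,Nf_2\ra .
$$
This pair has the form (\ref{eq-lattices}) with $u_1=e_1$, $v_1=f_1$,
$u_2=-Nf_2$ and $v_2=e_2$.

3) For $[2,N]$ we take $\la e_1,2e_2,f_1,Nf_2\ra$, with $M=1$ and $t=2N$.
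For $[6,6]$ we may assume that $T=\la e_1/3,e_2/3,e_2/2,f_2/2\ra$. We take
$\la e_1,2e_2,f_1,2f_2\ra\supset\la e_1,2e_2,3f_1,6f_2\ra$,
with $M=3$ and $t=4$.
\end{proof}

\section{Theta products of weight three}\label{sec-theta}

We put $\ee(x)=\exp(2\pi ix)$ and $\rho=\ee(1/3)$. Let $S$ be the lattice $\ZZ$
with $(x,x)=x^2$ or the root lattice $\ZZ[\rho]$ with $(x,x)=2|x|^2$.
For $x\in(S\otimes\QQ)^2$, $Z\in\HH_2$ and $W\in(S\otimes\CC)^2$ we put
$$
E_x(Z,W)=\ee\Bigl(\frac12\sum_{i,j}(x_i,x_j)Z_{ij}+\sum_i(x_i,W_i)\Bigr).
$$
A {\it theta function} of $S$ is a sum $\psi=\sum_{x\in(S^\vee)^2}c(x)E_x$ in which
$c(x)$ depends only on $x$ modulo $S^2$. A vector $p=(p',p'')\in S\otimes\QQ^4$
acts by the Heisenberg operator
$$
U_pE_x=\ee\bigl((x,p'')+\tfrac12(p',p'')\bigr)E_{x+p'} .
$$
We write $\la p,r\ra=(p',r'')-(p'',r')$, and we denote by $|\gamma$ the usual
action of $\Sp_4(\ZZ)$ on Jacobi forms of index $S$ and weight
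$\frac12\operatorname{rank}S$. For $n\in S\otimes\ZZ^4$ we have the standard relations
\begin{gather*}
U_pU_r=\ee\bigl(\tfrac12\la r,p\ra\bigr)U_{p+r},\qquad
U_n\psi=(-1)^{(n',n'')}\psi,\\
(U_p\psi)|\gamma=U_{p\gamma}(\psi|\gamma).
\end{gather*}

\begin{lemma}\label{lem-char}
Let $\psi\ne0$ be a theta function with $\psi|\gamma=v\psi$.
If $n=p\gamma-p$ lies in $S\otimes\ZZ^4$, then
$$
(U_p\psi)|\gamma=v\,\ee(Q_\gamma(p))\,U_p\psi,\qquad
Q_\gamma(p)=\tfrac12\bigl((n',n'')+\la p,n\ra\bigr).
$$
The function $Q_\gamma$ is a $\QQ/\ZZ$-valued quadratic form on the group of such $p$
modulo $S\otimes\ZZ^4$.
\end{lemma}

\begin{proof}
The formula follows from the three relations. Up to a constant, $U_p\psi$ depends only
on the class of $p$. Hence the same is true of $Q_\gamma(p)$ modulo $\ZZ$. It is a
homogeneous quadratic polynomial in $p$ because $n$ is linear in $p$.
\end{proof}

In particular $Q_\gamma$ is additive on elements of coprime orders. Its value on an
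element of order $2$, $3$ or $4$ is killed by $4$, $3$ or $8$ respectively.

\begin{theorem}\label{thm-four}
If $T$ is of type $[2,2,2,6]$ or $[2,2,12]$, then $\kappa(T)\ge0$.
\end{theorem}

\begin{proof}
Let $S=\ZZ$, $\theta=\sum_{x\in\ZZ^2}E_x$ and $\theta_s=U_s\theta$. For $\gamma$ in
the principal congruence subgroup $\Gamma(2)$ we have $\theta|\gamma=v\theta$
with $v^4=1$ (see \cite[Ch.~V]{I}). We put
$$
F(s_1,s_2,s_3,s_4)=
\det(\nabla_W\theta_{s_1},\nabla_W\theta_{s_2})\,\theta_{s_3}\theta_{s_4}\big|_{W=0}.
$$
This function has weight $3$, and any element of $\Sp_4(\ZZ)$ sends it to a multiple
of a function of the same kind. The determinant tends to zero as
$Z_{11}\to i\infty$, so $F$ is a cusp form. It is invariant under
$\gamma\in\Gamma(2)$ if $\gamma$ fixes the classes of all $s_k$ and
$\sum Q_\gamma(s_k)=0$. If $s=(a,b,a^*,b^*)$ with $|a|<1/2$, then the term of
$\theta_s$ of lowest order in $\ee(Z_{11})$ is a non-zero multiple of
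\begin{equation}\label{eq-lead}
\ee(\tfrac12a^2Z_{11}+aW_1)\,\vartheta_{b,b^*}(Z_{22},\,aZ_{12}+W_2),
\end{equation}
where $\vartheta_{b,b^*}$ is the Jacobi theta function with characteristic $(b,b^*)$.
We write $\vartheta=\vartheta_{1/2,1/2}$. We may assume that $T$ contains $t=e_1/3$.

1) Let $T\cong[2,2,2,6]$, so that $\Gamma(T)<\Gamma(2)$. We put $m=(e_2+f_2)/2$ and
$F=F(m+t,m,m+t,m+t)$. This form is invariant under $\Gamma(T)$, since
$4Q_\gamma(m)+3Q_\gamma(t)=0$. By (\ref{eq-lead}) its leading coefficient
is a non-zero multiple of $\vartheta(Z_{22},Z_{12}/3)^3\,\vartheta'(Z_{22},0)$.

2) Let $T\cong[2,2,12]$. We may assume that $T[2]$ is the orthogonal complement of
$\eps=e_1/2$ in the group of $2$-torsion points. Let $u$ be twice an element of
order $4$ of $T$. We may also assume that $u=\eps$ or $u=\eps+f_2/2$. The form
$F=F(t,t+u,t+u,0)$ is invariant under $\Gamma(T)\cap\Gamma(2)$, since
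$3Q_\gamma(t)+2Q_\gamma(u)=0$.

This subgroup has index $2$ in $\Gamma(T)$. An element $\gamma_0$ of the other
coset is congruent modulo $2$ to the transvection along $e_1$, so
$\theta|\gamma_0$ is a multiple of $\theta_\eps$. Thus $F|\gamma_0$
is a multiple of the form obtained by adding $\eps$ to all four characteristics.
The first coordinates of the characteristics of $F$ and $F|\gamma_0$ are,
modulo $\ZZ$,
$$
(\tfrac13,-\tfrac16,-\tfrac16,0)\qquad\text{and}\qquad
(-\tfrac16,\tfrac13,\tfrac13,\tfrac12).
$$
So $F|\gamma_0$ has order at least $1/4$ in $\ee(Z_{11})$. With $z=Z_{12}$, the
leading coefficient of the determinant in $F$ is a non-zero multiple of
$$
2\vartheta_{0,0}(z/3)\,\vartheta'_{0,b^*}(-z/6)
+\vartheta'_{0,0}(z/3)\,\vartheta_{0,b^*}(-z/6),\qquad b^*\in\{0,\tfrac12\}.
$$
The term $\ee(Z_{22}/2+z/3)$ occurs here with a non-zero coefficient.
Hence $F$ has order exactly $1/12$, and $F+F|\gamma_0$ is a non-zero
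cusp form for $\Gamma(T)$.
\end{proof}

\noindent
{\bf Remark.} The first case also follows from the work of Barth and Nieto on
$(1,3)$-polarised surfaces with a level $2$ structure (see \cite{BN} and \cite{GH}).
\medskip

For the next group we take $S=\ZZ[\rho]$. Let $\chi$ be the odd function on
$S^\vee/S\cong\ZZ/3$ with values $0,\pm1$. By the Macdonald identity for the
root system $A_2$ we have, for $w=a+b\rho\in S\otimes\CC$ and a constant $C\neq 0$,
\begin{equation}\label{eq-quark}
\Theta(\tau,w)=\sum_{y\in S^\vee}\chi(y)\,\ee\bigl(|y|^2\tau+(y,w)\bigr)
=C\,\frac{\vartheta(\tau,a)\vartheta(\tau,b)\vartheta(\tau,a-b)}{\eta(\tau)} .
\end{equation}
This function has a character of order $3$, which disappears in a product of three
copies. Such products are lifted in \cite[\S4]{G2} and \cite{GSZ}. We use a
triple product of the corresponding theta series of genus two.

\begin{theorem}\label{thm-18}
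If $T$ is non-isotropic of type $[2,18]$, then $\kappa(T)\ge0$.
\end{theorem}

\begin{proof}
The theta functions of $S$ form the Weil representation of $\Sp_4(\FF_3)$ of
dimension $9$. Its odd part has dimension $4$. The transvection along $f_1$ is
$Z_{11}\mapsto Z_{11}+1$, and it multiplies $E_x$ by $1$ if $x_1\in S$ and
by $\rho$ otherwise. So it fixes exactly one line in the odd part.
Therefore, for every non-zero $e\in\FF_3^4$, the transvection along $e$ fixes
exactly one line $\CC\psi_e$ in the odd part, and $\psi_e|\gamma$ is a
multiple of $\psi_{e\gamma}$. We have
$$
\psi_{f_1}=\sum_{x_1\in S,\ x_2\in S^\vee}\chi(x_2)E_x,\qquad
\psi_{e_1}=\sum_{x_1,\,x_2\in S^\vee}\chi(x_2)E_x,
$$
where the second formula follows from the first by Poisson summation in $x_1$.
The stabiliser of $e$ in $\Sp_4(\FF_3)$ is generated by elements of order $3$.
Hence it acts on $\psi_e$ by a character $v$ with $v^3=1$.

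We may assume that $T$ is generated by
$$
P=\tfrac19e_1,\qquad \eps_1=\tfrac32e_1,\qquad \eps_2=\tfrac32(f_1+f_2).
$$
We put $\eps_3=\eps_1+\eps_2$ and $e=9P$, and we define
$$
g_{j,k}=U_{\rho\otimes\eps_k}U_{1\otimes jP}\,\psi_e\big|_{W=0},\qquad
\Psi=g_{1,1}\,g_{4,2}-g_{4,1}\,g_{1,2},\qquad F=g_{1,3}\Psi .
$$
The functions $g_{j,k}$ have weight $1$. We show that $F$ is a non-zero cusp form
for $\Gamma(T)$.

1) {\it Invariance.} For $\gamma\in\Gamma(T)$ and $s\in T$ we put
$\beta(s)=\la s,s\gamma-s\ra\in\QQ/\ZZ$. By Lemma \ref{lem-char},
$\gamma$ multiplies $g_{j,k}$ by $v\,\ee(j^2\beta(P)+\beta(\eps_k))$.
The pairing $\la s,s'\gamma-s'\ra$ on $T$ is symmetric modulo $\ZZ$.
So $\beta$ is additive on $T[2]$ and $\sum_k\beta(\eps_k)=0$.
Moreover $(1+1+16)\beta(P)=0$. Hence both terms of $F$ are invariant.

2) {\it Cuspidality.} For $\gamma\in\Sp_4(\ZZ)$ the function $\Psi|\gamma$ is,
up to a constant, given by the same formula as $\Psi$ with
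$P\gamma$, $\eps_k\gamma$, $e\gamma$ in place of $P$, $\eps_k$, $e$.
We keep the old letters for these vectors. The Siegel operator $\Phi$, that is
the limit $Z_{11}\to i\infty$, is multiplicative and retains the terms with $x_1=0$.
Let $a\in\frac19\ZZ$ and $b_k\in\frac32\ZZ$ be the first coordinates of $P$ and
$\eps_k$. The two operators in $g_{j,k}$ shift $x_1\in S^\vee$ by $ja+\rho b_k$.
So $\Phi g_{j,k}=0$ unless $a\in\ZZ$ and $b_k\in3\ZZ$, and we may assume that this
holds for $k=1,2$. Then $e$ is orthogonal to $f_1$ modulo $3$.

If $e\not\equiv\pm f_1$, then an element of $\Sp_4(\FF_3)$ fixing $f_1$ takes
$e$ to $f_2$. Therefore the transvection along $f_1$ multiplies $\psi_e$ by $\rho$,
as it does $\psi_{f_2}$. All terms of $\psi_e$ then have $x_1\notin S$, and
$\Phi g_{j,k}=0$.

If $e\equiv\pm f_1$, then $3P\equiv\pm f_1/3$ modulo $\ZZ^4$, and for some
constant $c$
$$
U_{1\otimes4P}\,\psi_e=c\,U_{\pm1\otimes f_1/3}\,U_{1\otimes P}\,\psi_e .
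$$
The operator $U_{\pm1\otimes f_1/3}$ multiplies $E_x$ by $\ee(\pm(x_1,1)/3)$.
The terms which contribute to $\Phi g_{j,k}$ have $x_1=-\rho b_k\in3S$
at this stage, so the factor is $1$. Thus $\Phi g_{4,k}=c\,\Phi g_{1,k}$
for $k=1,2$. In all cases $\Phi(\Psi|\gamma)=0$. So $\Psi$ and $F$ are cusp forms.

3) {\it Non-vanishing.} We return to the original vectors. Up to roots of unity
in the individual terms, we have
\begin{align*}
g_{j,1}&=\sum_{\xi\in2j+27\rho+6\sqrt{-3}S}
\ee\bigl(|\xi|^2Z_{11}/324\bigr)\,\Theta(Z_{22},\,\xi Z_{12}/18),\\
g_{j,2}&=\sum_{\xi\in2j+6\sqrt{-3}S}
\ee\bigl(|\xi|^2Z_{11}/324\bigr)\,\Theta(Z_{22},\,\xi Z_{12}/18+3\rho/2).
\end{align*}
In both sums $|\xi|^2\equiv4j^2$ modulo $9$. This norm is odd in the first sum
and divisible by $4$ in the second. So $g_{1,1}g_{4,2}$ has order at least
$13+28$ in $\ee(Z_{11}/324)$. The cosets for $g_{4,1}$ and $g_{1,2}$
contain $2-3\rho$ and $2$, of norms $19$ and $4$. These are their unique shortest
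vectors, because $6\sqrt{-3}S$ has minimal norm $108>4\cdot19$. By (\ref{eq-quark})
the corresponding terms are not zero. So $g_{4,1}g_{1,2}$ has order $23$
and $\Psi\ne0$. Finally, some $\gamma\equiv1\bmod9$ takes the class of $\eps_2$
to that of $\eps_3$. Hence $g_{1,3}$ is a non-zero multiple of $g_{1,2}|\gamma$.
\end{proof}

\section{Covers of $\PP^3$ and points of order four}\label{sec-planes}

We recall the formulae of $2$-descent (see \cite{S}). Let $J$ be the Jacobian of
$y^2=f(x)$, where $f$ is a monic squarefree quintic over a field $K$ of
characteristic $0$, and let $R=K[x]/(f)$. There is a homomorphism
$\delta\colon J(K)\to R^*/R^{*2}$ with kernel $2J(K)$, and its values have square norm.
Let $D$ be represented by an effective divisor of degree $2$ whose $x$-coordinates
are the roots of a monic quadratic $u$ prime to $f$. Then $\delta(D)=u$.
For a root $r\in K$ of $f$, the value of $\delta$ on $(r,0)-\infty$ is $f'(r)$
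at $r$ and $r-x$ at the other roots. The component of $\delta(D)$ at $r$ is the
Kummer class of the character which sends a Galois automorphism $\sigma$ to the Weil
pairing of $\sigma D'-D'$ with $(r,0)-\infty$, where $2D'=D$.

We apply this to the well-known family
\begin{equation}\label{eq-abcd}
y^2=x(x+a^2)(x+b^2)(x+c^2)(x+d^2).
\end{equation}
We label its Weierstrass points by $0,a,b,c,d,\infty$. Points of order $2$ are
pairs of labels, and the components of $\delta$ are $\delta_0,\delta_a,\dots,\delta_d$.
Let $\sigma_i$ be the elementary symmetric functions of $a,b,c,d$. The right hand
side of (\ref{eq-abcd}) equals
$$
x^2(\sigma_1x-\sigma_3)^2+x\,u^2,\qquad u=x^2-\sigma_2x+\sigma_4 .
$$
So the equations $u=0$, $y=x(\sigma_1x-\sigma_3)$ define a point $P$ with
$2P=\{0,\infty\}$. The sixteen choices of signs of $a,b,c,d$ give all
halves of $\{0,\infty\}$. Modulo squares and up to permutations of the letters,
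\begin{equation}\label{eq-delta}
\begin{aligned}
\delta_0(P)&=abcd,&\delta_a(P)&=a(a+b)(a+c)(a+d),\\
\delta_0\{a,\infty\}&=-1,&\delta_b\{a,\infty\}&=b^2-a^2,\\
\delta_a\{a,b\}&=(c^2-a^2)(d^2-a^2),\quad&\delta_c\{a,b\}&=(c^2-a^2)(c^2-b^2),
\end{aligned}
\end{equation}
and $\delta_0\{a,b\}=1$.

Let $K=\CC(X(T))$, where $2T\ne0$. The generic curve with its level structure has no
automorphisms, so it is defined over $K$, and $T$ consists of $K$-points of its
Jacobian $A$. Now consider any curve over $K$ with three moduli whose Jacobian has
rational $2$-torsion and a rational point $P$ of order $4$. Since $\delta(2P)=1$, the
curve has the form (\ref{eq-abcd}), with $a,b,c,d\in K$ and with $P$ as above.
This makes $K$ a finite extension of $\CC(\PP^3)$.

The next lemma extends the usual criterion for double octics (see \cite{CS}).

\begin{lemma}\label{lem-planes}
Let $K$ be a finite extension of $\CC(\PP^3)$. Consider distinct planes
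$\{l_i=0\}$ with rational weights $0<c_i\le1/2$ such that $\sum c_i=4$.
For a non-empty intersection $Y$ of some of these planes we put
$$
\alpha(Y)=\codim Y-\sum_{l_i|_Y=0}c_i .
$$
Suppose that always $\alpha(Y)\ge1/2$. Suppose also that for each $Y$ with
$\alpha(Y)<1$ some form of even degree is a square in $K$ and has odd
multiplicity along $Y$. Then $K$ has non-negative Kodaira dimension.
\end{lemma}

\begin{proof}
Let $\omega_0$ be the generator of $H^0(\Omega^3_{\PP^3}(4))$.
For a suitable $m>0$ the expression
$\omega=(\omega_0/\prod l_i^{c_i})^m$ is a rational $m$-canonical form.
Consider a divisorial valuation of $K$, lying over a valuation $v$ of $\CC(\PP^3)$
with ramification index $e$. The order of $\omega$ along it is
$m(e\,\alpha(v)-1)$, where $\alpha(v)$ is the log discrepancy of $v$ for the
weighted arrangement.

We blow up all the points $Y$ and then all the lines $Y$. The result is a divisor with
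simple normal crossings. Its components correspond to the subspaces $Y$ and
have log discrepancies $\alpha(Y)\ge1/2$. Hence $\alpha(v)\ge1$ for every
other $v$. For a component with $\alpha(Y)<1$ we have $e\ge2$ by assumption.
So $\omega$ is regular on every smooth projective model of $K$.
\end{proof}

For eight planes of weight $1/2$ the first condition says that no line lies on four
planes and no point lies on six. The second condition concerns the planes,
the triple lines and the fivefold points. It holds automatically if the product
of the eight linear forms is a square in $K$.

\begin{theorem}\label{thm-planes}
If $T$ is real of type $[2,2,4,4]$, $[2,2,2,8]$, $[4,12]$ or $[4,8]$,
then $\kappa(T)\ge0$.
\end{theorem}

\begin{proof}
Let $K=\CC(X(T))$. All planes below are mirrors of the root system $B_4$.
The only lines on four such mirrors are those where two coordinates vanish.

1) Let $T\cong[2,2,4,4]$. The plane $2T$ is isotropic, so we may assume that it is
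generated by $\{0,\infty\}$ and $\{a,b\}$. By (\ref{eq-delta}) the octic
$$
(c^2-a^2)(c^2-b^2)(d^2-a^2)(d^2-b^2)
$$
is a square in $K$. A line lies on at most two of its planes and a point on at most
four. So Lemma \ref{lem-planes} applies.

2) Let $T\cong[2,2,2,8]$. Then $\delta_a(P),\dots,\delta_d(P)$ are squares in $K$.
We give weight $1/4$ to the four coordinate planes and weight $1/2$ to the six planes
$a+b,\dots,c+d$. Each of the ten planes occurs simply in one of these squares.
The total weight along a line is at most $1$. At a point it is at most $2$,
except at the four coordinate points, where it is $9/4$. At $a=b=c=0$ the form
$\delta_a(P)$ has multiplicity $3$, and the other three points are similar.
So Lemma \ref{lem-planes} applies.

3) In the two remaining cases $T[2]$ is an isotropic plane. Let
$\pi\colon A\to A'=A/T[2]$. The surface $A'$ is the Jacobian of a curve over $K$ with
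three moduli. The isotropic plane $L=\pi(A[2])$ is dual to $T[2]$, so it consists of
$K$-points. Moreover $A'[2]=L\oplus\pi(T[4])$. Hence $A'[2]\subset A'(K)$.
If $T\cong[4,12]$, then $A'(K)$ contains $[2,2,2,6]$, and we apply
Theorem \ref{thm-four}.

4) Let $T\cong[4,8]$. Then $\pi(T)$ is generated by a point $P$ of order $4$ and a
point $D$ of order $2$, and we write $A'$ as the Jacobian of (\ref{eq-abcd}).
Each point of $\pi(T)$ has a half whose Galois conjugates differ from it by
elements of $L$. Therefore $\delta_i\delta_j$ is trivial on $P$ and on $D$
for every pair $\{i,j\}\in L$, where we put $\delta_\infty=1$.
The three non-zero elements of $L$ form a partition of the six labels, and none
of them lies in $\la2P,D\ra$. We may permute the letters and replace $D$ by
$D+2P$. This leaves two cases.

If $D$ is orthogonal to $2P$, then $D=\{a,b\}$, and $L$ contains $\{0,a\}$
and $\{c,\infty\}$. The product $\delta_0(P)\delta_a(P)\delta_c(P)\delta_c(D)$ is a
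square in $K$. Modulo squares it is the octic
$$
bd\,(a+b)(a+d)(c+d)(b-c)(a-c)(a+c).
$$
No line lies on four of these planes. A point with non-zero coordinates
misses $b$, $d$ and one of $a\pm c$. A coordinate point lies on
four or five planes, and any other point on at most four.
So Lemma \ref{lem-planes} applies.

If $D$ is not orthogonal to $2P$, then $D=\{a,\infty\}$, and $L$ contains $\{0,b\}$
and $\{c,\infty\}$. Now the four forms
\begin{gather*}
h_1=acd(a+b)(b+c)(b+d),\qquad h_2=c(a+c)(b+c)(c+d),\\
h_3=b^2-a^2,\qquad h_4=c^2-a^2
\end{gather*}
are squares in $K$. We give weight $1/2$ to the planes
$$
d,\quad a\pm b,\quad a\pm c,\quad b+c,\quad b+d,\quad c+d .
$$
Each of them occurs simply in some $h_i$, and there are no fourfold lines.
The triple lines are $a=b=-c$ and $a=-b=c$, and $h_3$ has multiplicity $1$ along both.
The only point on more than four planes is $a=b=c=0$. It lies on five, and $h_2$
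has multiplicity $3$ there. So Lemma \ref{lem-planes} applies again.
\end{proof}

\section{The unirational families}\label{sec-fam}

Let $f=U^2-cH^3$ be a squarefree binary sextic, where $U$ is a cubic and $H$ is a
quadratic form. On the curve $y^2=f$ the divisor $\{H=0,\ y=U\}$, minus a canonical
divisor, is a rational point of order $3$ of the Jacobian. This point and $f$ determine
$U$, and they determine $H$ up to a factor. A Jacobian has finitely many
points of a given order. So a three-parameter family has three moduli if its
parameters can be recovered, up to finitely many choices, from the curve and its
torsion points.

\begin{theorem}\label{thm-fam}
For each group $G$ in {\rm(\ref{eq-max})} there is a curve of genus two with three
moduli, over a purely transcendental extension $K$ of $\QQ$, such that
$J(K)$ contains $G$.
\end{theorem}

\begin{proof}
1) For $[2,2,2,4]$ we have the family (\ref{eq-abcd}).

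In the next two cases we only ask that $s=c+d$ and $p=cd$ be rational. The point $P$
and three independent points of order $2$ remain rational. We regard $c$ as an element
of the quadratic algebra defined by $X^2-sX+p$.

2) {\it The group $[2,4,4]$.} By (\ref{eq-delta}) the point $\{a,b\}$ is divisible
by $2$ if $(c^2-a^2)(c^2-b^2)=r^2$ in the quadratic algebra and
$(c^2-a^2)(d^2-a^2)$ is a square. Let $Y$ be the finite cover of the parameter space
given by these two square roots. We write $r=c^2+\mu c+\lambda$. Then, for some $z$,
$$
(X^2+\mu X+\lambda)^2-(X^2-a^2)(X^2-b^2)=2\mu\,(X^2-sX+p)(X-z).
$$
So the data $s,p,r$ are birationally equivalent to $\mu$, $z$ and a square root of
$(z^2-a^2)(z^2-b^2)$. The values at $X=\pm a$ show that $(c^2-a^2)(d^2-a^2)$ equals
$z^2-a^2$ modulo squares. After the scaling $z=1$ we see that $Y$ is birational to the
product of the $\mu$-line and the two conics $1-a^2=u^2$ and $1-b^2=v^2$.
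Hence $Y$ is rational.

3) {\it The group $[2,2,8]$.} The point $P$ is divisible by $2$ if
$\delta_a(P)$ and $\delta_b(P)$ are squares and $sc(c+a)(c+b)=(\mu c+\lambda)^2$.
The last condition means that
$$
sX(X+a)(X+b)-(\mu X+\lambda)^2=s\,(X^2-sX+p)(X-z).
$$
So the data $p,\lambda,\mu$ are birationally equivalent to $z$ and square roots
of $s(s+z+a+b)$ and $sz(z+a)(z+b)$. The value at $X=-a$ shows that $\delta_a(P)$ equals
$a(a+b)s(z+a)$ modulo squares, and similarly for $b$. After the scaling $b=1$,
our four square roots generate the same field as $u,v,w,w'$, where
$$
u^2=\frac{(a+1)z}{z+a},\quad v^2=\frac{a(z+1)}{z+a},\quad w^2=\frac{az}{s},\quad
w'^2=1+\frac{z+a+1}{az}\,w^2 .
$$
Since $u^2-v^2=(z-a)/(z+a)$, both $a$ and $z$ lie in $\QQ(u,v)$. The last equation is
a conic over $\QQ(u,v)$ with the point $(w,w')=(0,1)$. So the cover is rational.

4) {\it The group $[2,2,6]$.} We use the Barth--Nieto quintic
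$\sum s_i=\sum s_i^{-1}=0$ (see \cite{BN}). If $s_1,\dots,s_4$ are free, then
$s_5+s_6$ and $s_5s_6$ are rational functions of them. We have
$\prod_{i=1}^6(X-s_i)=U(X^2)+kX^3$, and therefore
$$
\prod_{i=1}^6(x-s_i^2)=U(x)^2-k^2x^3 .
$$
This sextic has four rational roots. It is squarefree for
$(s_1,\dots,s_4)=(1,2,3,4)$. The point of order $3$ determines the coordinate $x$
up to scaling and inversion, so the family has three moduli.

5) {\it The group $[2,10]$.} We follow Elkies (see \cite{E}). For a quadratic polynomial
$q$ we put $q_1=q-x$ and
$$
f=(q-xq_1)^2+4q^2q_1=(q+xq_1)^2+4qq_1^2 .
$$
Let $D$ and $D_1$ be the points of $J$ given by $\{q=0,\ y=-xq_1\}$ and
$\{q_1=0,\ y=q\}$. The two expressions for $f$ give $2D+D_1=0$ and $-D+2D_1=0$,
so $D$ has order $5$. Together with $f$ it determines $q^2q_1$, $qq_1^2$ and
$q\pm xq_1$. Hence it determines $x$ and $q$, and the family has three moduli.
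The reduced curve $f=0$ in the $(x,q)$-plane has the parametrisation
$$
x=u^2(1-2u)/(1-u)^2,\qquad q=-u^4/(1-u)^2 ,
$$
and a general parabola $q=q(x)$ meets it in six distinct points. The parabola through
three free points of this curve gives three rational roots of $f$.

6) {\it The group $[2,12]$.} We put $h_0=sx+t$, $h_1=1-h_0$, $h_2=x-h_0$ and
$$
H=h_0h_1+h_0h_2+h_1h_2=x-h_0^2,\qquad q_i=h_i^2-kH .
$$
With $U=h_0h_1h_2+kH(h_0+h_1+h_2)$ we have
$$
f=q_0q_1q_2=U^2-k(1+k)^2H^3 .
$$
For general $s,t$ and small $k\ne0$ this sextic is squarefree. The congruences
$U\equiv(1+k)Hh_i\bmod q_i$ recover the $h_i$ up to a common factor, and then
$x$, $s$, $t$ and $k$. So we have a family with three moduli and with torsion $[2,6]$.

We now take new parameters $a,b,w$. We put $\alpha=(a+1)^2-w$, $\beta=(b+1)^2-w$ and
$$
s=\frac{bw}{2\beta},\qquad t=\frac{aw}{2\alpha},\qquad
1+\frac1k=\frac{\alpha\beta}{abw}.
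$$
This substitution is dominant, because $w=4st(1+1/k)$ and then $a$ and $b$
satisfy quadratic equations. From $q_1=q_0+1-2h_0$ and $q_2=q_0+x^2-2xh_0$ we get
$$
q_1=\nu_1q_0+\alpha\Bigl(\frac{h_0}a-\frac{a+1}\alpha\Bigr)^2,\qquad
q_2=\nu_2q_0+\beta\Bigl(\frac{h_0}b-\frac{b+1}\beta\,x\Bigr)^2 .
$$
Here, with $v=w-1$,
\begin{gather*}
\nu_1=\frac{Q+bR}{a^2\beta},\qquad \nu_2=\frac{Q+aR}{b^2\alpha},\\
Q=-v^2+2v(a+b)-3ab,\qquad R=v(a+b)-2ab .
\end{gather*}
Let $Y$ be the cover given by $n_1^2=Q+bR$ and $n_2^2=Q+aR$. On $Y$ both
$\nu_2\alpha$ and $\nu_1\beta$ are squares. So, for $q=\nu_1\nu_2q_0$ and
some linear polynomials $l_1$ and $l_2$,
$$
(\nu_1\nu_2)^2f=q(q+l_1^2)(q+l_2^2)=q^2(l_1+l_2)^2+q(q-l_1l_2)^2 .
$$
Hence the point of order $2$ defined by $q$ has a rational half, supported on
$q=l_1l_2$, and the torsion contains $[2,12]$.

The forms $Q$ and $R$ are quadratic in $a,b,v$. So the projection from the origin maps
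$Y$ birationally onto the cubic threefold
$$
an_1^2-bn_2^2=(a-b)\,Q(a,b,v)\quad\text{in }\PP^4 .
$$
This irreducible cubic has the point $(a:b:v:n_1:n_2)=(1:1:1:0:0)$ of multiplicity $2$.
Therefore $Y$ is rational over $\QQ$.

7) {\it The group $[3,6]$.} As in \cite{BFT} we factor a difference of two cubes over
a cubic algebra. Let $\beta^3=\lambda$, and let $\Nm$ be the norm of the algebra
generated by $\beta$. The pairs $(\lambda,\nu)$ with $\Nm\nu=1$ form a
threefold, which is unirational by the formula $\nu=\mu^3/\Nm\mu$. We put
$$
l_1=(1-\beta)x+\nu(1-k\beta),\qquad l_2=(1+\beta)x+\nu^{-1}(1+k\beta).
$$
The vanishing of the coefficient of $\beta$ in $l_1l_2$ is one linear equation in $k$,
and we let $k$ be its solution. Then $l_1l_2=H_1-\beta^2H_2$ with monic quadratic
polynomials $H_i$. We put $U_{1,2}=(\Nm l_1\pm\Nm l_2)/2$. Taking norms we get
$$
f=U_1^2-H_1^3=U_2^2-\lambda^2H_2^3 .
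$$
Both $U_1$ and $H_1$ are monic with constant term $1$. So $0$ and $\infty$ are roots
of $f$. For $\lambda=8$ and $\nu=(8+4\beta-\beta^2)/12$ the equation for $k$ is
$4k=1$, and
\begin{gather*}
H_1=x^2-\tfrac12x+1,\qquad H_2=x^2-\tfrac18x+\tfrac1{16},\\
64f=x\,(256x^4-220x^3+228x^2-55x+16).
\end{gather*}
This $f$ is squarefree and $H_1\ne H_2$. So the general curve is smooth, its two
points of order $3$ are independent, and its torsion contains $[3,6]$.
The torsion points determine, up to finitely many choices, the coordinate $x$,
then $H_1$, $H_2$, $\lambda$ and $k$, and then the factor $l_1$ of $H_1-\beta^2H_2$.
Hence the family has three moduli.
\end{proof}

\noindent
{\bf Conclusion.}
For the sixteen groups of Theorem \ref{thm-main}, the curves over $\QQ$ with
$G\subset J(\QQ)$ are Zariski dense in the moduli space of genus two curves.
For any other non-cyclic group, no rational curve passes through a very general point
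of a component of $A_2(G)$ defined over $\QQ$. This does not exclude families with
one or two moduli, and many such families are known (see \cite{HLP} and \cite{BNSS}).

We have not considered cyclic groups, nor components which are defined only over a
larger cyclotomic field. It would also be interesting to find the exact Kodaira
dimensions of the threefolds of \S\ref{sec-lift}--\S\ref{sec-planes}.
By the Bombieri--Lang conjecture, only components which are not of general type
could give further non-cyclic groups occurring for a Zariski dense set of curves
over $\QQ$.

\end{document}
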